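\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsfonts,amsthm}
\usepackage{enumerate}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bD}{\mathbb{D}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\BDiff}{\mathrm{BDiff}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\hq}{/\!\!/}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title[Groups of $C^1$ diffeomorphisms with no smoother action]{Finitely generated groups of $C^1$ diffeomorphisms with no smoother faithful action}
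\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 2$ we construct a finitely generated group of $C^1$ diffeomorphisms of the $n$-sphere that is not isomorphic to a group of $C^{1+\alpha}$ diffeomorphisms of any compact $n$-manifold, for any $\alpha>0$. The same method gives a finitely generated group of smooth diffeomorphisms of the circle with no faithful $C^{1+\alpha}$ action on any compact manifold of nonzero Euler characteristic.
\end{abstract}

\maketitle

\section{Statement of the results}

All manifolds on which groups act in this paper are smooth and connected. For such a manifold $M$, let $\Diff^r(M)$ be its group of $C^r$ diffeomorphisms and let $\Diff^r_0(M)$ be the identity component. For $0<\alpha\leq 1$, a map is of class $C^{1+\alpha}$ if it is $C^1$ and its derivative is locally $\alpha$-H\"older. For $\alpha=1$ this means that the derivative is locally Lipschitz. Thus there are inclusions
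\[
\Diff^2(M)\subset \Diff^{1+\alpha}(M)\subset \Diff^1(M).
\]

The {\it critical regularity problem} asks whether diffeomorphism groups of different regularities can be told apart by the isomorphism types of their finitely generated subgroups. In dimension one it is well understood. Every finitely generated torsion-free nilpotent group acts faithfully on the interval by $C^1$ diffeomorphisms (Farb--Franks \cite{FF}), whereas only the abelian ones do so by $C^2$ diffeomorphisms (Plante--Thurston \cite{PT}). Navas \cite{Navas} found a finitely generated group that separates $C^1$ from all the classes $C^{1+\alpha}$. Kim--Koberda \cite{KK} separated any two regularities on compact one-manifolds, and Mann--Wolff \cite{MW} gave a second approach.

In higher dimensions, Harrison \cite{Har1,Har2} constructed $C^r$ diffeomorphisms that are not topologically conjugate to $C^{r+1}$ diffeomorphisms. This is a statement about one particular action, and the group that acts is infinite cyclic. The theorems of Hurtado \cite{Hurtado} and Chen--Mann \cite{CM} do constrain arbitrary actions, but they concern the whole uncountable diffeomorphism group. That leaves the following question (see \cite{KKbook} and \cite{MW} for background).

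\begin{quest}\label{question}
Let $M$ be a closed manifold of dimension at least two and let $1\leq r<s$. Does $\Diff^r(M)$ have a finitely generated subgroup that is not isomorphic to any subgroup of $\Diff^s(M)$?
\end{quest}

We are not aware of an earlier example for any such $M$, $r$ and $s$. We answer the question for $r=1$ and all $s>1$, for a class of manifolds that includes the spheres of all dimensions.

\subsection{Groups of critical regularity one}
For spheres, the groups that we find do not become smoother even if one is allowed to change the manifold and to raise its dimension.

\begin{thm}\label{spheres}
For every $n\geq 2$ there is a finitely generated subgroup of $\Diff^1_0(\bS^n)$ that has no faithful $C^{1+\alpha}$ action, for any $\alpha>0$, on any compact manifold of dimension less than $n(n+1)/2$. In particular, it is not isomorphic to a subgroup of $\Diff^{1+\alpha}(\bS^n)$.
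\end{thm}

This is the case $G=\mathrm{SO}(n+1)$ of a theorem about manifolds with symmetry. We say that a manifold $N$, possibly noncompact or with boundary, has {\it finite type} if $H_*(N;\bZ)$ is finitely generated.

\begin{thm}\label{main}
Let $G$ be a nontrivial compact connected Lie group acting smoothly and effectively on a closed manifold $M$. There is a finitely generated subgroup $\Pi\subset\Diff^1_0(M)$ with the following property. If $\Pi$ acts faithfully by $C^{1+\alpha}$ diffeomorphisms, for some $\alpha>0$, on a manifold $N$ of finite type, then
\begin{enumerate}[\rm(i)]
\item $H^j(N;\bQ)\neq 0$ for some $j\geq \dim G$, and in particular $\dim N\geq\dim G$;
\item $\chi(N)=0$;
\item if $N$ is closed and oriented, all its Pontryagin numbers vanish.
\end{enumerate}
\end{thm}

Taking $N=M$, we obtain

\begin{cor}\label{answer}
Question \ref{question} has a positive answer for $r=1$ and every $s>1$ in each of the following cases:
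\begin{enumerate}[\rm(a)]
\item a compact Lie group of dimension greater than $\dim M$ acts smoothly and effectively on $M$;
\item $M$ has a nontrivial smooth circle action, and either $\chi(M)\neq0$ or $M$ is oriented and has a nonzero Pontryagin number.
\end{enumerate}
\end{cor}

Case (a) includes the spheres and projective spaces of dimension at least two, the nonabelian compact connected Lie groups, and the products $P\times\bS^k$ where $P$ is any closed manifold and $k(k-1)/2>\dim P$. Case (b) includes the compact toric manifolds.

\begin{rem}
Some finiteness hypothesis on $N$ is necessary, because every finitely generated group is the deck group of a covering of a closed surface.
\end{rem}

\begin{rem}
The group $\Pi$ has elements of every prime order, and the proof depends on them. It says nothing about manifolds whose diffeomorphism groups are torsion-free, and it does not address Question \ref{question} for $r>1$.
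\end{rem}

The method comes from Nariman's work on braid groups \cite{NarBraid}. He uses the Mather--Thurston theorem to replace the classifying space of a discrete diffeomorphism group by a homology equivalent space of bundle maps. He then maps into that space in a way that no group homomorphism could, and concludes that certain lifting problems have no cohomological obstruction. We use a map of the same kind to {\it create} an obstruction. Its source is the classifying space $\B G$ of the topological group $G$. Through it, every action of $\Pi$ on $N$ gives rise to something that is homologically an action of $G$ on $N$. Bott's vanishing theorem forces this homological action to be almost free, and the three conclusions of Theorem \ref{main} follow.

\subsection{Smooth groups and the Euler characteristic}
When $G$ acts freely, the required map exists for $C^\infty$ diffeomorphisms as well.

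\begin{thm}\label{smooth}
If the action of $G$ on $M$ is free, then the group $\Pi$ in Theorem \ref{main} can be chosen inside $\Diff^\infty_0(M)$.
\end{thm}

Ghys \cite{Ghys} proved that the action of $\Diff^\infty_0(\bS^n)$ on the sphere does not extend to a differentiable action on the ball. Cohomological obstructions to extension problems of this type were studied by Bowden \cite{Bowden} and Mann--Nariman \cite{MN}. Applied to the Hopf action of the circle, Theorem \ref{smooth} gives a single finitely generated group that is obstructed in all dimensions, with no condition on the boundary values.

\begin{cor}\label{circle}
For every odd $n\geq1$ there is a finitely generated subgroup of $\Diff^\infty_0(\bS^n)$ that has no faithful $C^{1+\alpha}$ action, for any $\alpha>0$, on any manifold of finite type with nonzero Euler characteristic. In particular it has no such action on $\bR^m$, $\bD^m$ or $\bS^{2m}$ for any $m\geq 1$.
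\end{cor}

\begin{rem}
For $M=G$, Theorem \ref{smooth} gives a finitely generated subgroup of $\Diff^\infty_0(G)$ with no faithful $C^{1+\alpha}$ action on a compact manifold of smaller dimension. So in that theorem the bound in (i) is attained.
\end{rem}

\subsection{Surfaces of higher genus}
The closed oriented surface $\Sigma_g$ of genus $g\geq2$ has no nontrivial circle action. For $g\geq5$ the mapping class group can play the role of $G$. Morita's obstruction \cite{Morita} to realizing that group by diffeomorphisms then becomes an obstruction to embedding an abstract group.

\begin{thm}\label{surfaces}
For $g\geq 5$ there is a finitely generated subgroup of $\Diff^1(\Sigma_g)$ that is not isomorphic to a subgroup of $\Diff^{1+\alpha}(\Sigma_g)$ for any $\alpha>1/\lfloor (g-1)/2\rfloor$. In particular, it is not isomorphic to a subgroup of $\Diff^2(\Sigma_g)$.
\end{thm}

\section*{Sources of the ideas}
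Besides \cite{NarBraid} and the theorems quoted in Section \ref{recollection}, we draw on the following. That a free torus action yields bundles which are flat up to bordism is due to Nariman \cite{NarSphere}, and for the circle it goes back to Morita \cite{MoritaCircle}. The use of finite cyclic groups to detect integral Pontryagin classes of foliations is due to Bott and Heitsch \cite{BH}. Theorem \ref{bott} is Bott's theorem \cite{Bott} in the $C^2$ case. Its proof for H\"older derivatives is in the spirit of the almost flat bundles of Connes--Gromov--Moscovici \cite{CGM} and of the extension of the Godbillon--Vey invariant by Hurder--Katok \cite{HK}. The passage from $p$-torsion subgroups to a torus in Section \ref{freeness} is a standard device of Borel's equivariant cohomology.

\section{Homological actions of compact Lie groups}

We first construct a countable group of diffeomorphisms of $M$ that carries a homological copy of $\B G$. We then show that the Pontryagin classes of a $C^{1+\alpha}$ action are nilpotent, and combine the two statements to prove Theorems \ref{main} and \ref{smooth}. Throughout, $M$ is a closed manifold of dimension $n\geq1$, and $r$ is either $1$ or $\infty$.

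\subsection{Recollection from foliation theory}\label{recollection}
We write $Y\hq H=\mathrm{E}H\times_H Y$ for the Borel construction, and $H^\delta$ for a topological group $H$ made discrete. A map is {\it acyclic} if its homotopy fibers have the integral homology of a point. Acyclic maps are homology isomorphisms and are stable under homotopy pullback. Conversely, a homology isomorphism to a simply connected space is acyclic.

Let $\Gamma^r_n$ be Haefliger's groupoid of germs of $C^r$ diffeomorphisms of $\bR^n$ (see \cite{Haefliger}). Taking derivatives defines a map
\[
\nu:\B\Gamma^r_n\to \mathrm{BGL}_n(\bR),
\]
which we take to be a fibration, with fiber $\overline{\B\Gamma}{}^r_n$. Let $\gamma$ be the universal vector bundle on $\mathrm{BGL}_n(\bR)$, and put
\[
\mathcal{M}^r(M)=\mathrm{Bun}(TM,\nu^*\gamma)\hq \Diff^r_0(M),
\]
where $\mathrm{Bun}$ denotes the space of fiberwise linear isomorphisms covering an arbitrary continuous map.

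Suppose that $Z\to Y$ is an $M$-bundle with structure group $\Diff^r_0(M)$. Lifts of its classifying map to $\mathcal{M}^r(M)$ correspond to bundle maps from the vertical tangent bundle of $Z$ to $\nu^*\gamma$. So the space of lifts is weakly equivalent to the space of sections of a fibration over $Z$ with fiber $\overline{\B\Gamma}{}^r_n$. The foliation of a flat bundle provides such a lift, and in the universal case this is a map
\[
f_M:\BDiff^r_0(M)^\delta\to\mathcal{M}^r(M)
\]
over $\BDiff^r_0(M)$. We use the following four theorems.

\begin{enumerate}[(A)]
\item (Mather, Thurston \cite{Thurston,MatherHom}) The map $f_M$ induces an isomorphism on integral homology. See \cite[Section 1.2]{NarStable} and \cite[Section 2.1]{NarBraid} for this formulation, and \cite{Meigniez} for a proof that covers all regularities $r\geq1$.
\item The space $\overline{\B\Gamma}{}^\infty_n$ is $(n+1)$-connected (Thurston \cite{Thurston}), and $\overline{\B\Gamma}{}^1_n$ is weakly contractible (Tsuboi \cite{Tsuboi}).
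\item (Epstein, Mather, Thurston \cite{Epstein,MatherComm,Thurston}) The group $\Diff^r_0(M)$ is simple.
\item (Le Roux--Mann \cite{LRM}) Every countable subgroup of $\Diff^r_0(M)$ lies in a finitely generated subgroup of $\Diff^r_0(M)$.
\end{enumerate}

The references for (C) and (D) assume that $r\neq n+1$, which holds for our two values of $r$. By (B), the space $\mathrm{Bun}(TM,\nu^*\gamma)$ is simply connected. The space $\BDiff^r_0(M)$ is simply connected too, and hence so is $\mathcal{M}^r(M)$. Therefore (A) implies that $f_M$ is acyclic.

\subsection{A flat model for $\B G$}\label{model}
Let $G\subset \Diff^\infty_0(M)$ be a nontrivial compact connected Lie group. In this subsection we assume that
\begin{equation}\label{hypothesis}
\text{either } r=1,\quad\text{or } r=\infty \text{ and } G \text{ acts freely on } M.
\end{equation}
The inclusion of a finite subgroup $F\subset G$ factors through the discrete group $\Diff^r_0(M)^\delta$. The inclusion of $G$ itself does not factor continuously in this way, but after composing with $f_M$ the difference disappears.

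\begin{lem}\label{section}
There is a map $s:\B G\to\mathcal{M}^r(M)$ such that, for every finite subgroup $F\subset G$, the square
\[
\begin{tikzcd}
\B F\arrow[r]\arrow[d] & \BDiff^r_0(M)^\delta\arrow[d,"f_M"]\\
\B G\arrow[r,"s"] & \mathcal{M}^r(M)
\end{tikzcd}
\]
commutes up to homotopy. The unlabeled maps are induced by the inclusions.
\end{lem}

\begin{proof}
For a closed subgroup $H\subset G$, let $L_H$ be the space of lifts of the map $\B H\to\BDiff^r_0(M)$ to $\mathcal{M}^r(M)$. It is weakly equivalent to the space of sections of a fibration over $M\hq H$ with fiber $\overline{\B\Gamma}{}^r_n$.

We claim that $L_H$ is nonempty and path connected. If $r=1$, this holds because the fiber is weakly contractible. If $G$ acts freely, then $M\hq H$ is homotopy equivalent to the manifold $M/H$, which has dimension at most $n$. The claim then follows from (B) by obstruction theory.

Choose $s\in L_G$. The two ways around the square are points of $L_F$, so they are homotopic.
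\end{proof}

Fix a maximal torus $T\subset G$. For a prime $p$, let $T_p=\{t\in T: t^p=1\}$. This is a nontrivial elementary abelian $p$-group.

\begin{defn}\label{flatmodel}
A {\it flat model for $\B G$} in a discrete group $\Lambda$ consists of a connected CW complex $X$, maps
\[
\B G\xleftarrow{\ a\ }X\xrightarrow{\ b\ }\B\Lambda,
\]
and a map $j_p:\B T_p\to X$ for each prime $p$, such that
\begin{enumerate}[(a)]
\item $a$ is acyclic;
\item $a\circ j_p$ is homotopic to the map induced by $T_p\subset G$;
\item $b\circ j_p$ is injective on fundamental groups.
\end{enumerate}
\end{defn}

\begin{prop}\label{countable}
Under the assumption \eqref{hypothesis}, there is a flat model for $\B G$ in a countably infinite simple subgroup $\Lambda\subset\Diff^r_0(M)$.
\end{prop}

\begin{proof}
Let $\mathcal{X}$ be a CW approximation to the homotopy pullback of $s$ and $f_M$. Since $f_M$ is acyclic, so is the projection $\mathcal{X}\to\B G$. Lemma \ref{section} provides maps $j_p:\B T_p\to\mathcal{X}$ that make $\mathcal{X}$ a flat model for $\B G$ in $\Diff^r_0(M)^\delta$. It remains to make the data countable.

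The group $H_*(\mathcal{X};\bZ)\cong H_*(\B G;\bZ)$ is countable, and we may take each $\B T_p$ to be a countable complex. So there is a countable connected subcomplex $X^{(0)}\subset\mathcal{X}$ that contains the images of all the $j_p$ and whose homology surjects onto that of $\mathcal{X}$. Given a countable connected subcomplex $X^{(i)}$, choose a larger one $X^{(i+1)}$ in which the countable kernel of $H_*(X^{(i)};\bZ)\to H_*(\mathcal{X};\bZ)$ dies.

Let $X$ be the union of the $X^{(i)}$. Then $X\to\mathcal{X}$ is a homology isomorphism, and hence so is the composite $a:X\to\B G$. As $\B G$ is simply connected, $a$ is acyclic.

Let $\Lambda_0\subset\Diff^r_0(M)$ be the image of the countable group $\pi_1(X)$. By (C), any countable subgroup $\Lambda_i$ lies in a countable subgroup $\Lambda_{i+1}$ such that, for every nontrivial $h\in\Lambda_i$, the normal closure of $h$ in $\Lambda_{i+1}$ contains $\Lambda_i$. The union $\Lambda$ of the $\Lambda_i$ is countable and simple. The map $X\to\BDiff^r_0(M)^\delta$ factors up to homotopy through a map $b:X\to\B\Lambda$, and conditions (b) and (c) are inherited from $\mathcal{X}$. By (c), the group $\Lambda$ has elements of every prime order, so it is infinite.
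\end{proof}

\subsection{Bott vanishing for H\"older derivatives}
If a discrete group $\Lambda$ acts on a manifold $N$ by $C^1$ diffeomorphisms, we denote by $\tau$ the vector bundle $TN\hq\Lambda\to N\hq\Lambda$, and also any pullback of it.

\begin{thm}\label{bott}
Let $\Lambda$ act by $C^{1+\alpha}$ diffeomorphisms on a $d$-dimensional manifold $N$ without boundary, where $0<\alpha\leq1$. If $k\alpha>d$, then every monomial of cohomological degree $2k$ in the Pontryagin classes of $\tau$ vanishes in $H^{2k}(N\hq\Lambda;\bR)$.
\end{thm}

\begin{proof}
It suffices to evaluate the monomial on an integral cycle. Such a cycle lies over a finite subcomplex of a triangulated model of $\B\Lambda$, and this subcomplex is homotopy equivalent to an open subset $U$ of a Euclidean space. So we may replace $N\hq\Lambda$ by a flat $N$-bundle $Z\to U$.

The space $Z$ is covered by {\it foliated charts} with coordinates $(t,x)$, where $t\in U$ and $x\in\bR^d$. The coordinate changes are locally of the form $(t,x)\mapsto(t,h(x))$ with $h$ of class $C^{1+\alpha}$. Thus $Z$ is a $C^{1+\alpha}$ manifold, and the partial derivatives $\partial_t$ do not depend on the chart. Each chart gives a coordinate frame of $\tau$, and the transition matrices $Dh(x)$ between these frames are killed by $\partial_t$.

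By Whitney's theorem we can also fix a $C^\infty$ structure on $Z$ that is compatible with its $C^1$ structure. We use it only in Step 3. Let $z$ be a smooth $2k$-cycle for this structure, and let $K$ be a compact neighborhood of its support.

\smallskip
{\it Step 1: frames in a fixed bundle of class $C^{1+\alpha}$.}
Call a function $u$ on an open subset of $Z$ {\it admissible} if $\partial_tu$ exists and both $u$ and $\partial_t u$ are locally $\alpha$-H\"older. This does not depend on the foliated chart. Functions of class $C^{1+\alpha}$ are admissible, and so are the entries of $Dh(x)$. A smooth function of finitely many admissible functions is admissible.

Let $Z_0$ be a relatively compact open neighborhood of $K$. Using finitely many foliated charts and a $C^{1+\alpha}$ partition of unity, we obtain a fiberwise injective linear map $\iota:\tau|_{Z_0}\to\bR^l$ whose matrix in every coordinate frame is admissible. Let $P_0$ be the orthogonal projection onto its image. It is a continuous function on $Z_0$.

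Choose a $C^{1+\alpha}$ function $P$ on $Z_0$, with values in the orthogonal projections of rank $d$, such that $\|P-P_0\|<1$. Then $P\iota$ is an isomorphism from $\tau|_{Z_0}$ to the bundle $\operatorname{im}P$.

Choose finitely many foliated charts $W_i\subset Z_0$, and relatively compact open subsets $W_i'\Subset W_i$ that cover $K$. The map $P\iota$ sends the coordinate frame over $W_i$ to an admissible $l\times d$ matrix function $e_i$ of rank $d$, with $Pe_i=e_i$. For $l\times d$ matrices $e,e'$ of rank $d$, put
\[
\Psi(e,e')=(e^{\top}e)^{-1}e^{\top}e'.
\]
This is a smooth function, and $e'=e\,\Psi(e,e')$ whenever $e$ and $e'$ have the same image. Hence $\Psi(e_i,e_j)$ is the transition matrix between two coordinate frames, and
\begin{equation}\label{leafwise}
\partial_t\,\Psi(e_i,e_j)=0.
\end{equation}

\smallskip
{\it Step 2: mollification.}
Let $\eta_\epsilon(x)=\epsilon^{-d}\eta(x/\epsilon)$, where $\eta$ is a compactly supported smooth function on $\bR^d$ of integral one. For small $\epsilon$, define on a neighborhood of $\overline{W_i'}$
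\[
e_i^\epsilon=P\cdot(\eta_\epsilon*e_i),
\]
where the convolution is in the variable $x$ of the chart $W_i$. This is a $C^1$ function. Since $e_i$ and $\partial_te_i$ are $\alpha$-H\"older and $e_i^\epsilon-e_i=P(\eta_\epsilon*e_i-e_i)$, we have
\[
e_i^\epsilon-e_i=O(\epsilon^\alpha),\qquad
\partial_te_i^\epsilon-\partial_te_i=O(\epsilon^\alpha),\qquad
\partial_xe_i^\epsilon=O(\epsilon^{\alpha-1}),
\]
uniformly on $\overline{W_i'}$. These estimates keep their form under a change of foliated chart.

For small $\epsilon$, the function $e_i^\epsilon$ is therefore a frame of $\operatorname{im}P$, and the transition matrices $g_{ij}=\Psi(e_i^\epsilon,e_j^\epsilon)$ and their inverses are uniformly bounded. By the chain rule and \eqref{leafwise},
\begin{equation}\label{estimate}
\partial_tg_{ij}=O(\epsilon^\alpha),\qquad \partial_xg_{ij}=O(\epsilon^{\alpha-1}).
\end{equation}

\smallskip
{\it Step 3: curvature.}
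For each $\epsilon$, replace $P$ by a $C^\infty$ family of projections $P'$ that is close to $P$ in the $C^1$ topology. Replace $e_i^\epsilon$ by the product of $P'$ with a $C^\infty$ function that is close to $e_i^\epsilon$ in the $C^1$ topology. The bounds \eqref{estimate} involve only first derivatives, so they persist if the approximations are close enough. We now have a smooth bundle, isomorphic to $\tau$ near $K$, and smooth frames over the sets $W_i'$ whose transition matrices satisfy \eqref{estimate}.

Let $\phi_i$ be smooth functions, independent of $\epsilon$, that are supported in $W_i'$ and sum to one near $K$. Let $\nabla_i$ be the connection for which the $i$th frame is parallel, and put $\nabla=\sum_i\phi_i\nabla_i$. Write $A_{ij}=g_{ij}^{-1}dg_{ij}$, so that $dA_{ij}=-A_{ij}\wedge A_{ij}$. In the $j$th frame, $\nabla$ has connection form $\theta=\sum_i\phi_iA_{ij}$ and curvature
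\[
\Omega=\sum_id\phi_i\wedge A_{ij}-\sum_i\phi_i\,A_{ij}\wedge A_{ij}+\theta\wedge\theta.
\]

Expand differential forms in monomials in the $dt$'s and $dx$'s. Say that a family of forms depending on $\epsilon$ has {\it order $\mu$} if the coefficient of each monomial containing exactly $q$ of the $dx$'s is $O(\epsilon^{\mu-q})$. Orders add under wedge products. The forms $d\phi_i$ have order $0$, and the entries of $A_{ij}$ have order $\alpha$ by \eqref{estimate}. So the entries of $\Omega$ have order $\alpha$.

The Chern--Weil form of our monomial is a homogeneous polynomial of degree $k$ in the entries of $\Omega$, and hence has order $k\alpha$. Since always $q\leq d$, this form is $O(\epsilon^{k\alpha-d})$ uniformly on $K$. Its integral over $z$ is independent of $\epsilon$ and tends to zero with $\epsilon$. So the integral vanishes.
\end{proof}

\subsection{Freeness of the torsion subgroups}\label{freeness}
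We can now describe the actions of any simple group that carries a flat model.

\begin{thm}\label{technical}
Let $G$ be a nontrivial compact connected Lie group, and let $\Lambda$ be an infinite simple group in which there is a flat model for $\B G$. If $\Lambda$ acts nontrivially by $C^{1+\alpha}$ diffeomorphisms on a manifold $N$ of finite type, then $N$ satisfies {\rm(i)}, {\rm(ii)} and {\rm(iii)} of Theorem \ref{main}.
\end{thm}

We fix the data of the theorem for the rest of this subsection. Replacing $N$ by its interior, we may assume that it has no boundary. Let $d=\dim N$.

Since $\Lambda$ is simple, the action is faithful. Since $\Lambda$ has no nontrivial finite quotient, it acts trivially on the finite groups $H_*(N;\bF_p)$ and $H_*(N;\bZ)\otimes\bZ/q$ for all $q\geq1$. Hence it acts trivially on the finitely generated group $H_*(N;\bZ)$. Consequently, in the Serre spectral sequences of all the $N$-bundles below, the coefficient systems over $\bZ$, $\bQ$ and $\bF_p$ are constant.

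Let $E\to X$ be the pullback along $b$ of the bundle $N\hq\Lambda\to\B\Lambda$. Let $Q\to X$ be the principal $G$-bundle classified by $a$. The space $Q$ is a homotopy fiber of $a$, so it is acyclic. For a closed subgroup $H\subset G$, put
\[
X_H=Q/H,\qquad E_H=E\times_XX_H.
\]
Then $E_G=E$, and $E_1\to E_H$ is a principal $H$-bundle, where $1$ denotes the trivial subgroup.

The classifying map $X_H\to\B H$ has homotopy fiber $Q$, so it is a homology isomorphism. From the Serre spectral sequence of $N\to E_H\to X_H$ we read off two facts. First, the integral homology of $E_H$ is finitely generated in each degree. Second,
\begin{equation}\label{fiber}
H^*(E_1;\bQ)\cong H^*(N;\bQ).
\end{equation}
So $E_1$ is a space with the homology of $N$ on which the topological group $G$ acts, and $E$ is its homotopy quotient.

By Definition \ref{flatmodel}(c), the map $b\circ j_p$ defines a faithful action of $T_p$ on $N$. The Borel construction $N\hq T_p$ is the pullback of $E$ along $j_p$.

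\begin{lem}\label{free}
For all but finitely many primes $p$, the group $T_p$ acts freely on $N$.
\end{lem}

\begin{proof}
By Theorem \ref{bott}, there is an integer $c\geq1$ such that $p_i(\tau)^c=0$ in $H^*(E;\bR)$ for all $i\geq1$. The homology of $E$ is finitely generated in each degree, and $p_i(\tau)=0$ for $i>d/2$. So there is an integer $m\geq1$ such that
\begin{equation}\label{torsion}
m\cdot p_i(\tau)^c=0\quad\text{in } H^*(E;\bZ)\quad\text{for all } i\geq1.
\end{equation}
Let $p$ be an odd prime that does not divide $m$, and let $C\subset T_p$ be a subgroup of order $p$. We show that $C$ has no fixed point.

Suppose that $C$ fixes $y\in N$. The point $y$ determines a map $\B C\to N\hq T_p\to E$. The pullback of $\tau$ along this map is the vector bundle associated with the representation $T_yN$ of $C$.

This representation is the sum of a trivial representation and of planes on which a generator of $C$ rotates through angles $2\pi w_1/p,\dots,2\pi w_v/p$, with each $w_j$ prime to $p$. Its total Pontryagin class modulo $p$ is
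\[
\prod_{j=1}^v(1+w_j^2u^2)\in\bF_p[u]\subset H^*(\B C;\bF_p),\qquad \deg u=2.
\]
If $v\geq1$, then $p_v=(w_1\cdots w_v)^2u^{2v}$ is not nilpotent, which contradicts \eqref{torsion}. So $C$ acts trivially on $T_yN$.

Let $\psi$ be a chart on a $C$-invariant neighborhood of $y$. The average $p^{-1}\sum_{h\in C}\psi\circ h$ is a $C$-invariant $C^1$ map with the same derivative at $y$ as $\psi$. It is therefore injective near $y$, so $C$ acts trivially near $y$.

We have shown that the fixed set of $C$ is open. It is also closed, and it is not all of $N$ because the action is faithful. As $N$ is connected, the fixed set is empty.
\end{proof}

\begin{lem}\label{finite}
We have $H^j(E;\bQ)=0$ for $j>d$.
\end{lem}

\begin{proof}
Fix a prime $p$ for which $T_p$ acts freely. Then $N\hq T_p$ is homotopy equivalent to the $d$-manifold $N/T_p$, so its mod $p$ cohomology vanishes above degree $d$. We transfer this vanishing to $E_{T_p}$, then to $E_T$, and then to $E$.

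By Definition \ref{flatmodel}(b), the principal bundle $j_p^*Q$ is isomorphic to $\mathrm{E}T_p\times_{T_p}G$. Hence $j_p$ lifts to a map $\tilde\jmath_p:\B T_p\to X_{T_p}$ whose composite with $X_{T_p}\to\B T_p$ is homotopic to the identity. So $\tilde\jmath_p$ is a homology isomorphism. It is covered by a map of $N$-bundles $N\hq T_p\to E_{T_p}$. Comparing Serre spectral sequences, we get
\[
H^*(E_{T_p};\bF_p)\cong H^*(N\hq T_p;\bF_p).
\]

Next, the bundle $E_{T_p}\to E_T$ is a pullback of the bundle $\B T_p\to\B T$, whose fiber is the torus $T/T_p$. The restriction $H^*(\B T_p;\bF_p)\to H^*(T/T_p;\bF_p)$ is an isomorphism in degree one, and hence is surjective. By the Leray--Hirsch theorem, $H^*(E_T;\bF_p)$ injects into $H^*(E_{T_p};\bF_p)$, and so it vanishes above degree $d$. Because the homology of $E_T$ is finitely generated in each degree, $H^*(E_T;\bQ)$ also vanishes above degree $d$.

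Finally, the bundle $E_T\to E$ is a pullback of $\B T\to\B G$. By Borel's theorem, $H^*(\B T;\bQ)\to H^*(G/T;\bQ)$ is surjective. A second application of the Leray--Hirsch theorem shows that $H^*(E;\bQ)$ injects into $H^*(E_T;\bQ)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{technical}]
Since $G$ is connected, \eqref{fiber} shows that the Serre spectral sequence of the principal $G$-bundle $E_1\to E$ has the form
\[
H^i(E;\bQ)\otimes H^j(G;\bQ)\ \Longrightarrow\ H^{i+j}(N;\bQ).
\]
By Lemma \ref{finite}, its second page is finite dimensional.

Let $i_0\geq0$ be the top degree in which $H^*(E;\bQ)$ is nonzero. The term with $(i,j)=(i_0,\dim G)$ is nonzero, and it neither receives nor supports a differential. So $H^{i_0+\dim G}(N;\bQ)\neq0$, which is (i). The same spectral sequence gives $\chi(N)=\chi(E)\chi(G)=0$, which is (ii).

Suppose that $N$ is closed and oriented. By Lemma \ref{free}, for every large odd prime $p$ a group $C$ of order $p$ acts freely on $N$, necessarily preserving the orientation. The bundle $TN$ is pulled back along the degree $p$ covering $N\to N/C$. So the Pontryagin numbers of $N$ are divisible by every large prime, and (iii) follows.
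\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{smooth}]
Take $r=1$ for Theorem \ref{main} and $r=\infty$ for Theorem \ref{smooth}. Let $\Lambda\subset\Diff^r_0(M)$ be the countable group of Proposition \ref{countable}. By (D), it lies in a finitely generated subgroup $\Pi\subset\Diff^r_0(M)$. A faithful action of $\Pi$ restricts to a nontrivial action of $\Lambda$, to which Theorem \ref{technical} applies.
\end{proof}

\begin{rem}
The proof shows more than the failure of faithfulness. If $N$ has finite type and violates one of (i), (ii) and (iii), then every homomorphism $\Pi\to\Diff^{1+\alpha}(N)$ kills the infinite simple group $\Lambda$. Neither $\Pi$ nor $\Lambda$ depends on $N$ or on $\alpha$.
\end{rem}

\subsection{Replacing $G$ by the mapping class group}
Fix $g\geq5$. Let $\Mod_g$ and $\Mod_g^\pm$ be the mapping class group and the extended mapping class group of $\Sigma_g$. For an oriented $\Sigma_g$-bundle with vertical Euler class $e$, let $\kappa_i$ be the integral of $e^{i+1}$ along the fiber. We need the following results.

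\begin{enumerate}[(1)]
\item The group $\Mod_g$ is finitely generated and perfect, and $\Mod_g^\pm$ is residually finite (see \cite{FM}).
\item Every nontrivial endomorphism of $\Mod_g$ is an automorphism (Aramayona--Souto \cite{AS}), and every automorphism is conjugation by an element of $\Mod_g^\pm$ (Ivanov \cite{Ivanov}).
\item The class $\kappa_{g-2}\in H^{2g-4}(\Mod_g;\bQ)$ is nonzero (Faber \cite{Faber}). Faber detects it by pairing with $\lambda_g\lambda_{g-1}$, a class that vanishes on the boundary of the Deligne--Mumford compactification. So his result holds in cohomology as well as in the Chow ring.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{surfaces}]
Let $\Diff^1_+(\Sigma_g)$ be the orientation preserving subgroup. By (A) and (B), the map $\BDiff^1_0(\Sigma_g)^\delta\to\BDiff^1_0(\Sigma_g)$ is acyclic. Its target is contractible by the Earle--Eells theorem \cite{EE}. Hence the projection
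\[
\pi:\Diff^1_+(\Sigma_g)^\delta\to\Mod_g
\]
has acyclic kernel, and it induces an isomorphism on group homology. By (3), the class $\pi^*\kappa_{g-2}$ is nonzero on some cycle $z$ of the bar complex.

Choose a countable subgroup $\Delta\subset\Diff^1_+(\Sigma_g)$ that surjects onto $\Mod_g$. Require also that it contain the finitely many elements occurring in $z$, an involution $\sigma$, and infinitely many elements of $\Diff^1_0(\Sigma_g)$. As in the proof of Proposition \ref{countable}, we can adjoin countably many elements of $\Diff^1_0(\Sigma_g)$, in countably many stages, so as to make $\Lambda=\Delta\cap\Diff^1_0(\Sigma_g)$ simple.

By (D), the group $\Lambda$ lies in a finitely generated subgroup of $\Diff_0^1(\Sigma_g)$. Adding elements of $\Delta$ that lift a finite generating set of $\Mod_g$, we obtain a finitely generated group $\Pi$ that contains $\Delta$.

Put $j=\lfloor(g-1)/2\rfloor$, and suppose that $\rho:\Pi\to\Diff^{1+\alpha}(\Sigma_g)$ is injective for some $\alpha>1/j$. By (1), the induced homomorphism $\Delta\to\Mod_g^\pm$ kills the infinite simple group $\Lambda$. Since $\Delta/\Lambda\cong\Mod_g$ is perfect, this homomorphism equals $\varphi\circ\pi$ for some endomorphism $\varphi$ of $\Mod_g$.

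The diffeomorphism $\rho(\sigma)$ is a nontrivial orientation preserving involution. Its fixed points are isolated and have index one, so its Lefschetz number is nonnegative. As $\chi(\Sigma_g)<0$, it is not isotopic to the identity. Hence $\varphi$ is nontrivial, and (2) gives $\varphi^*\kappa_{g-2}=\pm\kappa_{g-2}$.

It follows that the class $\kappa_{g-2}$ of the flat bundle over $\B\Delta$ defined by $\rho$ is nonzero on $z$. On the other hand, Theorem \ref{bott} with $d=2$ and $k=2j$ shows that $e^{2j}=p_1(\tau)^j$ vanishes in the real cohomology of the total space of this bundle. Since $2j\leq g-1$, the class $e^{g-1}$ vanishes, and so does its fiber integral $\kappa_{g-2}$. This is a contradiction.
\end{proof}

\end{document}
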